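\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{mainthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\surj}{\twoheadrightarrow}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Cat}{\mathrm{Cat}^{f}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Fact}{Fact}
\DeclareMathOperator{\Cons}{Cons}
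\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sol}{Sol}

\begin{document}
\title{Chiral Categories of Finite Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
A module over a chiral algebra \cite{CHA} can be supported at several points of a curve, and these points are allowed to collide \cite{Ro}. The resulting categories over the powers of the curve are the model for the notion of a chiral category, which is the language used for fusion in the geometric Langlands program. Fusion can be encoded in three ways:
\begin{enumerate}
\item Topologically, as a braided monoidal category or, in the derived setting, an $E_2$-monoidal category.
\item By vector bundles of conformal blocks on configuration spaces, with regular singular connections and gluing isomorphisms.
\item As a chiral category, i.e.\ a factorizing family of crystals of categories on the powers of the curve.
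\end{enumerate}

For semisimple categories the first two descriptions agree \cite[Chapter 6]{BK}, and the passage from the second to the first underlies the work of Kazhdan and Lusztig \cite{KL}. Gaitsgory and Lurie announced that the first and third agree once holonomicity conditions are imposed on the chiral category; see the introductions to \cite{Ga} and \cite{Ro}. To our knowledge that work has not appeared, and the available constructions go from topology to algebraic geometry. Raskin \cite{Ras} attaches a chiral category to a symmetric monoidal category. Chen and Fu \cite{CF} attach a topological factorization category to an $E_2$-category, and compare it with its de Rham counterpart for a quantum torus. A Riemann--Hilbert correspondence for categories is outlined in \cite{TCC}. In the opposite direction one has to extract connections of finite rank from a crystal of categories, where none are given.

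We prove the equivalence for DG categories and in every dimension, and we show that \emph{holonomicity need not be assumed}. We consider translation equivariant chiral categories on $\mathbb{A}^d$ over $\mathbb{C}$. A small DG category is Ext-finite if its Hom complexes are bounded below and have finite dimensional cohomology in each degree. A chiral category is of finite type if its underlying quasi-coherent sheaves of categories are compactly generated and the compact objects of its fiber form an Ext-finite category.

\begin{mainthm}
The chiral operations of a chiral category of finite type are given by flat connections of finite rank. Moreover, the $\infty$-category of Ext-finite non-unital $E_{2d}$-monoidal DG categories is equivalent to:
\begin{itemize}
\item for $d\geq 2$, the $\infty$-category of all chiral categories of finite type on $\mathbb{A}^d$;
\item for $d=1$, the $\infty$-category of chiral categories of finite type on $\mathbb{A}^1$ whose binary operations, which are connections over $\mathbb{C}((z))$, have regular singularities.
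\end{itemize}
\end{mainthm}

The precise statements are Theorems \ref{hol} and \ref{main}. No semisimplicity, rigidity or $t$-structure is required. The condition for $d=1$ cannot be omitted, but it follows from symmetry under a single dilation that preserves a set of generators.

The main new step concerns a compact object near a diagonal. It defines a formal family of objects of the fiber, and such families need not be algebraizable. We show that the connection forces algebraizability, and this produces the tensor product. The deduction of differential equations from finiteness is parallel to Huang's theorem on intertwining operators \cite{Hu}, and the algebraization argument is in the spirit of the results on degenerations in \cite{JSZ}. Passing through constructible sheaves is the route suggested by \cite{TCC,CF}, and our gluing lemma is an elementary instance of the ideas of \cite{AMR}.

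After the conventions of section \ref{conv}, section \ref{chiral} contains the definitions and the statements. Section \ref{cons} constructs a fully faithful functor from $E_{2d}$-categories to chiral categories. Section \ref{fusion} proves algebraization and holonomicity, and section \ref{equiv} determines the essential image. Section \ref{compl} discusses the regularity condition and the case of abelian categories.

\section{Notation and Conventions}\label{conv}
The ground field is $k=\mathbb{C}$, and $X=\mathbb{A}^d$ with $d\geq 1$. Categories are $\infty$-categories. From now on, a DG category is a presentable stable $k$-linear category. Functors between DG categories are continuous, except possibly those introduced as right adjoints. We write $\Hom$ for Hom complexes and inner Homs, and $\Map$ for mapping spaces. If $\cA$ is a symmetric monoidal DG category, an $\cA$-linear functor $T$ is \emph{adjointable} if its right adjoint $T^R$ is continuous and $\cA$-linear. Adjointable functors are stable under composition and base change.

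A complex on a Noetherian scheme is \emph{coherent} if it is bounded below and has coherent cohomology sheaves. A small idempotent complete stable $k$-linear category $C$ is \emph{Ext-finite} if its Hom complexes are coherent over $k$. Such categories and exact functors form a symmetric monoidal category $\Cat$. We put $\bC=\mathrm{Ind}(C)$. An object $a\in\bC\otimes\cA$ is the same as an exact $k$-linear functor $C^{op}\to\cA$, written $N\mapsto\Hom(N,a)$. We call its values the \emph{matrix coefficients} of $a$.

For a smooth variety $Y$, let $D(Y)=\QCoh(Y_{dR})$ be the category of left $D$-modules. Restriction always means pullback of crystals, which is the $!$-pullback of right $D$-modules. A crystal of categories on $Y$ is a $D(Y)$-module $\cC$, and its underlying quasi-coherent sheaf of categories is
\[ \cC^q=\QCoh(Y)\otimes_{D(Y)}\cC .\]
We use the following standard facts.
\begin{enumerate}
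\item[(A)] Continuous adjoints of $\QCoh(Y)$-linear functors are linear. A $D(Y)$-linear functor $T$ has a continuous linear left (or right) adjoint as soon as $T^q$ does. Indeed, by 1-affineness of $Y_{dR}$ \cite{Ga2}, a $D(Y)$-module is the limit of its base changes to affine schemes over $Y_{dR}$, and these lift to $Y$.
\item[(B)] (Thomason--Neeman \cite{Ne}.) Let $\cN$ be a compactly generated $\QCoh(Y)$-module and $Y'\subset Y$ an open subset. The kernel of $\cN\to\cN|_{Y'}$ is generated by objects $c\otimes P$, with $c$ compact and $P$ a perfect complex supported off $Y'$. If $a\in\cN|_{Y'}$ is compact, then $a\oplus a[1]$ lifts to a compact object of $\cN$.
\item[(C)] (Derived Nakayama.) Let a Noetherian ring be complete for an ideal generated by a regular sequence. A complex over it is coherent if and only if it is derived complete and its reduction is coherent.
\end{enumerate}

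\section{Chiral Categories}\label{chiral}
\subsection{Spaces of Configurations}
For a nonempty finite set $I$, let $V_I=X^I/X$ be the quotient by simultaneous translations. It is a vector space, whose origin is the image of the main diagonal.

Let $\cJ$ be the category of chains of surjections $\alpha=(I\surj J\surj K)$ of finite sets, possibly empty. A morphism $\alpha\to\alpha'$ is a chain of surjections
\[ I'\surj I\surj J\surj J'\surj K'\surj K \]
inducing the structure maps of $\alpha$ and $\alpha'$. Let $\tilde U(\alpha)\subset X^I$ be the locus where $x_i\neq x_{i'}$ whenever $i$ and $i'$ have the same image in $K$ and different images in $J$. Put $U(\alpha)=\tilde U(\alpha)/X^K$. Then $U$ is a symmetric monoidal functor from $(\cJ,\sqcup)$ to varieties. For example,
\[ V_I=U(I\surj *\surj *)\ \supset\ U(I\surj J\surj *)\ \longrightarrow\ U(I\surj J\surj J)=\prod_{j\in J}V_{I_j}. \]
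The diagonals stratify $U(\alpha)$. The strata are indexed by factorizations $I\surj S\surj J$, and the stratum of type $S$ is $Y_S=U(S\surj S\surj K)$. Its \emph{star}, the union of the strata whose closure contains it, is $U(I\surj S\surj K)$.

Suppose that $\alpha\mapsto\mathbf{T}(\alpha)$ is a lax symmetric monoidal functor from $\cJ^{op}$ to categories. Let $\Fact(\mathbf T)$ be the category of symmetric monoidal cocartesian sections of the corresponding fibration. Its objects are families $a_\alpha\in\mathbf T(\alpha)$, coherently compatible with pullbacks and with $a_\alpha\boxtimes a_\beta\simeq a_{\alpha\sqcup\beta}$. If $\mathbf T\to\mathbf T'$ is an inclusion of components on all mapping spaces, then so is $\Fact(\mathbf T)\to\Fact(\mathbf T')$, and a morphism lifts if and only if its components do. If $\mathbf T\to\mathbf T'$ is fully faithful, the same criterion holds for objects.

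\begin{defn}
A chiral category is an object of $\Fact(\mathbf T)$, where $\mathbf T(\alpha)$ is the category of $D(U(\alpha))$-modules and adjointable functors.
\end{defn}

Thus a chiral category $\cC$ consists of $D(V_I)$-modules $\cC_I$, compatible with restriction to diagonals, together with factorization equivalences over the disjoint loci. This is the usual non-unital notion (cf.\ \cite{Ras}), with strong equivariance under translations. The \emph{fiber} of $\cC$ is $\cC_*$. Factorization gives canonical trivializations on the strata:
\begin{equation}\label{triv}
\cC(\alpha)|_{Y_S}\simeq \cC_*^{\otimes S}\otimes D(Y_S).
\end{equation}

\begin{defn}
A chiral category is of finite type if every $\cC_I^q$ is compactly generated and $\cC_*=\bC$ for an Ext-finite category $C$.
\end{defn}

By (A), the morphisms between chiral categories of finite type are the factorization functors that preserve compact objects of the categories $\cC_I^q$.

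\subsection{Chiral Operations}
Let $R=\cO(V_I)$, and let $\wh R$ be its completion at the origin. With its standard connection, $\wh R$ is a commutative algebra $\wh\cO\in D(V_I)$. For a locally closed union of strata $Y\subset V_I$, put
\[ \wh Y=Y\times_{V_I}\Spec\wh R,\qquad \wh D(Y)=\wh\cO\mbox{-mod}(D(Y)). \]
Then $\wh D(Y)^q=\QCoh(\wh Y)$.

Let $\cC$ be of finite type. The restriction $\cC_I\to\bC$ to the origin has a fully faithful right adjoint $N\mapsto\wh N$. For the category $D(V_I)$ the analogous functor sends $k$ to $\wh\cO$. Since right adjoints are lax linear, $\wh N$ is an $\wh\cO$-module. For $M\in C^{\otimes I}$ and $N\in C$, use (\ref{triv}) on the open stratum $Y_I$ to define the complex of \emph{chiral operations}
\[ H(M;N)=\Hom(M,\wh N|_{Y_I})\in\wh D(Y_I). \]
If $|I|=2$, the Cousin triangle identifies maps $\mathcal F\to H(M;N)$, up to a shift, with maps $j_*(M\otimes\mathcal F)\to\Delta_*N$, as in \cite{CHA}. By adjunction, the restriction of $\wh N$ to a diagonal $V_S$ is the corresponding object of $\cC_S$. So its matrix coefficients on the other strata are the operations of lower arity.

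By a \emph{connection} on $\wh Y_I$ we mean a coherent sheaf with a flat connection. It is locally free, because its Fitting ideals are stable under differentiation and $\wh R$ has no such ideals other than $0$ and $\wh R$.

\begin{thm}\label{hol}
If $\cC$ is of finite type, then each $H(M;N)$ is a coherent complex on $\wh Y_I$. In particular, its cohomology sheaves are vector bundles of finite rank with a flat connection.
\end{thm}

For $d=1$, call a connection on $\wh Y_I$ \emph{regular} if the following holds for each hyperplane $W=\{z_i=z_j\}$: its generic fiber has a lattice over the local ring of $\Spec\wh R$ at the generic point of $W$ which is stable under the vector fields on $V_I$ tangent to $W$. For $d\geq2$, every connection is declared regular. Regular connections are closed under subquotients, extensions, duals and tensor products.

\begin{defn}
A chiral category of finite type is regular if $H(M;N)$ has regular cohomology for $|I|=2$ and all $M,N$.
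\end{defn}

For $d=1$ this is the classical condition on connections over $k((z))$. For $d\geq 2$ it is empty.

\begin{thm}\label{main}
There is an equivalence
\[ \Phi:\{\mbox{Non-unital $E_{2d}$-algebras in }\Cat\}\longrightarrow\{\mbox{Regular Chiral Categories of Finite Type}\}. \]
The fiber of $\Phi(C)$ is $\bC$. Its operations $H(M_1\boxtimes\dots\boxtimes M_n;N)$ are obtained, by extension of scalars to $\wh\cO$, from the complex of regular algebraic connections on $Y_I$ corresponding to the local system $\Hom(M_1\otimes\dots\otimes M_n,N)$.
\end{thm}

\subsection{Discs}
A \emph{box} of type $S$ in $\tilde U(\alpha)$ is an open set $O=\prod_{i\in I}O_{s(i)}$. Here $s:I\surj S$ is part of a factorization $I\surj S\surj J$, each $O_s\subset X(\mathbb C)$ is homeomorphic to $\mathbb R^{2d}$, and the discs $O_s$ with the same image in $K$ are disjoint. The boxes form a basis of the topology. Let $\cP(\alpha)$ be the poset of boxes, and $E(\alpha)$ its localization at the inclusions that preserve the type. A morphism $\alpha\to\alpha'$ acts on boxes by keeping $S$ and the discs. This makes $\cP$ and $E$ symmetric monoidal functors on $\cJ$.

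\begin{lemma}\label{exit}
Presheaves on $E(\alpha)$ are the same as constructible sheaves on $U(\alpha)$, and $E(\alpha)^{op}$ is the exit path category of $U(\alpha)$.
\end{lemma}
\begin{proof}
We may replace $U(\alpha)$ by $\tilde U(\alpha)\simeq U(\alpha)\times X^K$. Let $G$ be a presheaf on $E(\alpha)$, and $G'$ the sheaf associated to the corresponding presheaf on boxes. Suppose that a box $O$ and a point $y\in O$ have the same type. Boxes of that type are cofinal among the neighborhoods of $y$, so $G(O)$ is the stalk $G'_y$. Hence $G'$ is constructible. Since $O$ is a conical neighborhood of $y$, we also have $G'(O)=G'_y$. Conversely, a constructible sheaf inverts the inclusions that preserve the type, and it is recovered from its values on boxes.

By \cite[A.9.3]{HA}, $E(\alpha)^{op}$ and the exit path category therefore have the same functors to spaces. Both are idempotent complete, since their endomorphisms are invertible, so they are equivalent.
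\end{proof}

\begin{propn}\label{discs}
The category $\Fact(\alpha\mapsto\Fun(E(\alpha),\Cat))$ is equivalent to the category of non-unital $E_{2d}$-algebras in $\Cat$.
\end{propn}
\begin{proof}
Let $\cP$ be the total category of pairs $(\alpha,O)$. The category in question consists of the symmetric monoidal functors $\cP\to\Cat$ that invert the morphisms which are bijective on $S$. Let $\mathrm{Disk}$ be the category of finite families of discs in $X(\mathbb C)$. A morphism is a surjection of index sets such that each disc is contained in its image, and discs with the same image are disjoint. We claim that the forgetful functor $\cP\to\mathrm{Disk}$ is a localization.

First forget $I$. This is a cocartesian fibration, with lifts given by composing $I\surj S\surj S'$. Each fiber has the initial object $I=S$. Next forget $J$ and $K$. This is a cartesian fibration, with lifts given by composing $S\surj S'\surj J'\surj K'$. Each fiber is contracted by the natural maps $(J,K)\leftarrow(S,K)\to(S,S)$. A cartesian or cocartesian fibration with weakly contractible fibers is a localization, which proves the claim.

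We are thus classifying symmetric monoidal functors $\mathrm{Disk}\to\Cat$ which invert the inclusions of one disc in another. These are the non-unital $E_{2d}$-algebras by \cite[5.4.5.15]{HA}.
\end{proof}

\section{Constructible Sheaves of Categories}\label{cons}
\subsection{Gluing}
Let $\cA$ be a symmetric monoidal DG category with an idempotent algebra $e$. We think of $e$ as defining an open set $U$ with complement $Z$. For an $\cA$-module $\cM$, put $\cM_U=e\otimes\cM$, and let $\cM_Z$ be the kernel of $\cM\to\cM_U$. Then $\cM_Z$ is also the quotient of $\cM$ by $\cM_U$. The restriction $\cM\to\cM_Z$ has a fully faithful right adjoint. Its image, the right orthogonal of $\cM_U$, consists of the \emph{complete} objects.

The right adjoint of a linear functor preserves complete objects. This applies to the forgetful functor $\cC\to\cC^q$ of a crystal of categories, whose left adjoint is induction. So that functor commutes with completion.

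\begin{lemma}\label{glue}
Let $T:\cM\to\cN$ be adjointable and an equivalence over $Z$. Then
\[ \cM\simeq\cM_U\times_{\cN_U}\cN .\]
\end{lemma}
\begin{proof}
A linear functor to this fiber product with adjointable components is adjointable, because its right adjoint is the fiber product of the right adjoints. The functor from $\cM$ is an equivalence over $U$ and over $Z$. Its unit and counit are linear, so they are isomorphisms over $U$ and $Z$, and hence everywhere.
\end{proof}

The hypothesis is stable under base change in $\cA$, and therefore so is the conclusion. Taking for $T$ the restriction to an open set containing $Z$, we recover Mayer--Vietoris.

\subsection{Categories of Sections}
Let $E$ be a category with finitely many isomorphism classes, all of whose endomorphisms are invertible. The connected components of its maximal groupoid are its \emph{strata}. A union of strata is \emph{open} if it contains the source of every morphism whose target it contains. The \emph{star} of a stratum is the smallest open set containing it. We call $E$ \emph{admissible} if, for every locally closed $E'\subset E$ and every $z\in E$, the categories $E'$ and $E'\times_EE_{/z}$ are finite.

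The simplices $[m]$ are admissible. So is $E(\alpha)$. Indeed, its slice at a point of type $S$ is the corresponding category for the normal cone $\prod_sV_{I_s}$, and algebraic stratifications have finite exit path categories \cite{HPT}.

Let $E$ be admissible and $F:E\to\Cat$ a functor. Let $\overline\Gamma(F)$ be the DG category of sections of the cocartesian fibration classified by $\mathrm{Ind}\circ F$. A section assigns to $y\in E$ an object $a(y)\in\mathrm{Ind}\,F(y)$, and to $\gamma:y\to y'$ a map $F(\gamma)a(y)\to a(y')$. Since $E$ is finite, sections with compact values are compact. Let $\Gamma(F)\subset\overline\Gamma(F)$ be the subcategory that they generate under colimits. It is a module over
\[ \Cons(E):=\Gamma(\Perf(k))=\mathrm{Ind}\,\Fun(E,\Perf(k)). \]
The construction is lax symmetric monoidal in the pair $(E,F)$.

For an open $E'\subset E$, the unit extended by zero is an idempotent algebra in $\Cons(E)$. Extension by zero preserves compact values. Hence the open and closed parts of $\Gamma(F)$ are the categories $\Gamma$ of the restrictions of $F$. Restriction to $E'$ also has a left adjoint $j_!$, given by
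\begin{equation}\label{shriek}
(j_!a)(z)=\underset{(\gamma:y\to z)\in E'\times_EE_{/z}}{\mathrm{colim}}\ F(\gamma)a(y).
\end{equation}
This colimit is finite, so $j_!$ preserves compact values.

\begin{lemma}\label{crit}
Let $f:\Gamma(F)\to\cN$ be a $\Cons(E)$-linear functor preserving compact objects. Suppose that for every open $U\subset E$ with complement $Z$, and every compact $a\in\Gamma(F)_U$, the object $f(j_!a)$ is left orthogonal to $\cN_Z$. Then $f$ is adjointable.
\end{lemma}
\begin{proof}
The functor $f^R$ is continuous. It carries $\cN_U$, the right orthogonal of $\cN_Z$, to $\Gamma(F)_U$. By hypothesis it also carries $\cN_Z$ to $\Gamma(F)_Z$. So it commutes with all the idempotents, and its linearity can be checked on each stratum $Y$. There it is automatic, since $\Cons(Y)$ is generated by dualizable objects.
\end{proof}

\begin{lemma}\label{const}
A natural transformation $F\to F'$ induces an adjointable functor $\Gamma(F)\to\Gamma(F')$. For the constant functor with value $C\in\Cat$, we have $\Gamma(C)=\bC\otimes\Cons(E)$.
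\end{lemma}
\begin{proof}
The induced functor commutes with $j_!$ by (\ref{shriek}), so Lemma \ref{crit} applies. For the second claim, both sides are full subcategories of $\Fun(E,\bC)$, and the right side is contained in the left. A section with compact values has coherent matrix coefficients. Each of these is the colimit of its truncations $\tau^{\leq m}$, and so lies in $\Cons(E)$. This gives the other inclusion.
\end{proof}

\begin{defn}
A functor $F:E\to\Cat$ is good if, for each stratum $Z$, its restriction to the star of $Z$ has a map to a constant functor $C_Z$ which is an equivalence over $Z$.
\end{defn}

Goodness is local, and is stable under pullbacks and tensor products. If $F$ is good and $Z$ is a closed stratum, we get an adjointable $\Cons(E)$-linear functor
\begin{equation}\label{TZ}
T_Z:\Gamma(F)\to\bC_Z\otimes\Cons(\mathrm{star}\,Z)
\end{equation}
which is an equivalence over $Z$.

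\begin{lemma}\label{bc}
Let $g_i:E\to E_i$ be functors between admissible categories, and let $F_i$ be good on $E_i$, for $i=1,2$. Then the natural functor
\[ \theta:\Cons(E)\underset{\Cons(E_1)\otimes\Cons(E_2)}{\otimes}\big(\Gamma(F_1)\otimes\Gamma(F_2)\big)\longrightarrow\Gamma(g_1^*F_1\otimes g_2^*F_2) \]
is an equivalence.
\end{lemma}
\begin{proof}
We induct on the number of strata of $E$. Let $Z\subset E$ be a closed stratum, mapping to strata $Z_i\subset E_i$. Its star maps to their stars. The maps $F_i\to C_{Z_i}$ give functors from both sides to $\bC_{Z_1}\otimes\bC_{Z_2}\otimes\Cons(\mathrm{star}\,Z)$. These functors commute with $\theta$, are adjointable, and are equivalences over $Z$. By induction, $\theta$ is an equivalence away from $Z$. Now apply Lemma \ref{glue} to both sides.
\end{proof}

\subsection{Full Faithfulness}
Write $\Map^{adj}$ for the space of adjointable linear functors.

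\begin{propn}\label{ff}
If $F$ and $F'$ are good, then $\Nat(F,F')\simeq\Map^{adj}(\Gamma(F),\Gamma(F'))$.
\end{propn}
\begin{proof}
First let $E=[m]$, where every functor is good and $\Gamma=\overline\Gamma$. We induct on $m$, the case $m=0$ being clear. Let $U=[m-1]$ and $C'=F'(m)$. We have
\[ \Nat(F,F')=\Nat(F|_U,F'|_U)\times_{\Nat(F|_U,C')}\Nat(F,C'). \]
Lemma \ref{glue}, applied to (\ref{TZ}) for $F'$, gives the same decomposition of $\Map^{adj}$. So we may assume that $F'$ is constant. Then $\Nat(F,C')=\Map(F(m),C')$, and restriction to the point $m$ is a left inverse of the map in question.

It remains to see that this restriction is an inclusion of components. An adjointable $f:\Gamma(F)\to\bC'\otimes\Cons(E)$ is determined by the linear functor $f^R$, hence by the restriction of $f^R$ to $\bC'\otimes1$. Constant sections are complete along $m$, because $m$ is terminal. So this restriction takes values in complete objects, on which evaluation at $m$ is fully faithful.

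For general $E$, we have $\overline\Gamma(F')=\lim_\sigma\Gamma(\sigma^*F')$, where $\sigma$ runs over the simplices $[m]\to E$. By Lemma \ref{bc},
\[ \Map_{\Cons(E)}(\Gamma(F),\overline\Gamma(F'))=\lim_\sigma\Map_{\Cons([m])}(\Gamma(\sigma^*F),\Gamma(\sigma^*F')). \]
By the first part, $\Nat(F,F')=\lim_\sigma\Nat(\sigma^*F,\sigma^*F')$ is the union of those components where all the functors on the right are adjointable. The space $\Map^{adj}(\Gamma(F),\Gamma(F'))$ is also a union of components. It is contained in $\Nat(F,F')$ because adjointability is stable under base change, and it contains $\Nat(F,F')$ by Lemma \ref{const}.
\end{proof}

\begin{cor}\label{local}
The property of a $\Cons(E)$-module of being $\Gamma(F)$ for a good $F$ is local on $E$.
\end{cor}
\begin{proof}
Let $E=E_1\cup E_2$ be an open cover, with good functors $F_1,F_2$ representing the module on the two parts. They agree on the intersection by Proposition \ref{ff}. Every simplex of $E$ lies in $E_1$ or $E_2$, so they glue to a good $F$. Both modules are then the same Mayer--Vietoris fiber product.
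\end{proof}

\subsection{The Riemann--Hilbert Functor}
Consider regular holonomic complexes $\mathcal F$ on $U(\alpha)$ whose restrictions to the strata are $\cO$-coherent. Let $\Sol(\mathcal F)$ be the solution complex, pulled back to $\tilde U(\alpha)$. By the Riemann--Hilbert correspondence \cite{HTT} and Lemma \ref{exit}, the functor
\[ \mathcal F\mapsto\big(O\mapsto R\Gamma(O,\Sol\mathcal F)^*\big) \]
is an equivalence onto $\Fun(E(\alpha),\Perf(k))$. It is symmetric monoidal and natural in $\alpha$, since $\Sol$ commutes with pullbacks and tensor products of regular holonomic complexes. Holonomic complexes are compact. So, for every locally closed union of strata $U\subset U(\alpha)$, we get a fully faithful symmetric monoidal functor
\[ \iota:\Cons(U)\to D(U). \]
Here $\Cons(U)$ refers to the corresponding part $E(U)$ of $E(\alpha)$. For $U\subset V_I$, put $\wh\iota=\wh\cO\otimes\iota:\Cons(U)\to\wh D(U)$.

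\begin{lemma}\label{emb}
For every $\Cons(U)$-module $\cM$, the functors
\[ \cM\to D(U)\otimes_{\Cons(U)}\cM\quad\mbox{and (if $U\subset V_I$)}\quad\cM\to\wh D(U)\otimes_{\Cons(U)}\cM \]
are fully faithful and adjointable over $\Cons(U)$. An object is in the image if and only if its restrictions to all strata are.
\end{lemma}
\begin{proof}
The $!$-extension of a holonomic complex from an open set is left orthogonal to all $D$-modules supported on the complement. It preserves regularity and constructibility, so it agrees with (\ref{shriek}). Hence $\iota$ is adjointable by Lemma \ref{crit}, and then so is $\wh\iota$.

The unit of the adjunction for $\wh\iota$ is tensoring with $1\to\iota^R(\wh\cO)$. For $a\in\Cons(V_I)$ we have
\[ \Hom(\iota a,\wh\cO)=\Hom(a(0),k)=\Hom(a,1), \]
since the origin is terminal in $E(V_I)$. So $\wh\iota$ is fully faithful. Now tensor the two linear adjunctions with $\cM$. The image consists of the objects on which the counit is invertible, and this can be checked on strata.
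\end{proof}

For a good $F$ on $E(U)$, put $\Phi(F)=D(U)\otimes_{\Cons(U)}\Gamma(F)$.

Let $C$ be a non-unital $E_{2d}$-algebra, and $\{F_\alpha\}$ the family given by Proposition \ref{discs}. Each $F_\alpha$ is good. Indeed, on the star $U(I\surj S\surj K)$ it is pulled back from $\prod_sV_{I_s}$, where the origin is terminal. By Lemma \ref{bc}, the categories $\Gamma(F_\alpha)$ are compatible with pullbacks and external products. So the $\Phi(F_\alpha)$ form a chiral category $\Phi(C)$.

\begin{propn}\label{phi}
The functor $\Phi$ is fully faithful. Each $\Phi(C)$ is regular and of finite type, with the operations described in Theorem \ref{main}.
\end{propn}
\begin{proof}
By Proposition \ref{ff}, the functor $C\mapsto\{\Gamma(F_\alpha)\}$ is fully faithful. By Lemma \ref{emb},
\[ \Map^{adj}(\Gamma(F),\Gamma(F'))\to\Map^{adj}(\Phi(F),\Phi(F')) \]
is the inclusion of the functors that carry $\Gamma(F)$ into $\Gamma(F')$. (The restriction of such a functor is adjointable, its right adjoint being a composite of three linear right adjoints.) This condition can be checked on strata. Under (\ref{triv}), a morphism of chiral categories has the form $f^{\otimes S}\otimes\mathrm{id}$ on each stratum, so it satisfies the condition. Hence $\Phi$ is fully faithful.

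We show by induction on the number of strata that $\Phi(F)^q$ is compactly generated for every good $F$. For a closed stratum $Z\subset U$, Lemma \ref{glue} gives
\[ \Phi(F)^q=\Phi(F|_{U-Z})^q\underset{\bC_Z\otimes\QCoh(\mathrm{star}\,Z-Z)}{\times}\bC_Z\otimes\QCoh(\mathrm{star}\,Z). \]
Both functors in this fiber product preserve compact objects, so an object with compact components is compact. By (B), such objects include generators of the part supported on $Z$, and a lift of $a\oplus a[1]$ for every compact $a$ over $U-Z$. Hence they generate.

Finally, let $T:\Phi(C)_I\to\bC\otimes D(V_I)$ be the base change of (\ref{TZ}) for the origin. For $N\in C$, the object $N\otimes\wh\cO$ is complete by (C), so $\wh N=T^R(N\otimes\wh\cO)$. Therefore $H(M;N)=\wh\cO\otimes\Hom(TM,N)$. On the open stratum, $TM$ is the local system of tensor products of $M$. This gives the stated formula, and regularity follows.
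\end{proof}

\section{Fusion}\label{fusion}
In this section $\cC$ is any chiral category of finite type, with fiber $\bC$.

\subsection{Formal Families}
For a power series ring $A$ over $k$ with maximal ideal $\fm$, put
\[ \wh C(A)=\lim_r\ C\otimes\Perf(A/\fm^r). \]
The Hom complexes of this category are complete, and their reductions are Hom complexes of $C$. By (C) they are coherent over $A$, and the functor $C\otimes\Perf(A)\to\wh C(A)$ is fully faithful. We call the objects of this thick subcategory \emph{algebraic}. Not every object is algebraic. For example, let $C$ consist of the perfect complexes on a line supported at the origin, and take a skyscraper sheaf moving away from the origin.

The map $\Spec R/\fm^r\to(V_I)_{dR}$ factors through the origin. So the restriction of $\cC_I^q$ to $\Spec R/\fm^r$ is canonically $\bC\otimes\QCoh(\Spec R/\fm^r)$. Thus every compact $c\in\cC_I^q$ defines an object $\wh c\in\wh C(\wh R)$.

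\begin{propn}\label{alg}
For every compact $c\in\cC_I^q$, the object $\wh c$ is algebraic.
\end{propn}

Let $\mathfrak a(c)\subset\wh R$ be the ideal of all $f$ such that $f\cdot\mathrm{id}_{\wh c}$ factors through an algebraic object. Let $\Delta=V_I-Y_I$ be the union of the diagonals.

\begin{lemma}\label{ideal}
Suppose that $c$ is compact and that $c|_{Y_I}$ underlies an object of $\cC_I|_{Y_I}$. Then the zero locus of $\mathfrak a(c)$ lies over $\Delta$.
\end{lemma}
\begin{proof}
Let $\mathfrak p\subset\wh R$ be a prime not lying over $\Delta$. Let $A$ be the completed local ring of $V_I\times V_I$ at the origin, with coordinates $x$ and $y$ on the two factors. Let $\mathfrak d\subset A$ be the ideal of the diagonal, and $\mathfrak q\supset\mathfrak d$ the preimage of $\mathfrak p$. The two projections give objects $\wh c_1,\wh c_2\in\wh C(A)$. Put $Q=\Hom(\wh c_1,\wh c_2)$.

We first show that $\wh c_1$ and $\wh c_2$ become isomorphic at $\mathfrak q$. On each infinitesimal neighborhood of the diagonal in $V_I\times V_I$, the two pullbacks of $\cC_I^q$ are identified, compatibly with their trivializations near the origin. Over $Y_I$, the connection on $c|_{Y_I}$ gives an isomorphism between the two pullbacks of $c$ which extends the identity. Since $c$ is compact, Homs out of it commute with localization. It follows that
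\[ \mathrm{id}\in H^0(Q\otimes_AA/\mathfrak d)_{\mathfrak q} \]
lifts to $H^0(Q\otimes_AA/\mathfrak d^r)_{\mathfrak q}$ for every $r$.

It then lifts to $H^0(Q)_{\mathfrak q}$. To see this, replace $Q_{\mathfrak q}$ by a truncation in high degree, which is represented by a bounded complex $(P,\partial)$ of finite free $A_{\mathfrak q}$-modules. If $v\in P^0$ represents the class, then $\partial v\in\partial(\mathfrak dP^0)+\mathfrak d^rP^1$ for all $r$. By Krull's intersection theorem, $\partial v\in\partial(\mathfrak dP^0)$, as required.

Clearing denominators, we get a map $u:\wh c_1\to\wh c_2$ which restricts on the diagonal to $h\cdot\mathrm{id}$, with $h\notin\mathfrak p$. The endomorphism complex of the cone of $u$ is coherent, and its reduction modulo $\mathfrak d$ vanishes at $\mathfrak q$. By Nakayama's lemma it vanishes at $\mathfrak q$. So some $f\in A-\mathfrak q$ kills the cone, and $f\cdot\mathrm{id}_{\wh c_1}$ factors through $\wh c_2$.

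Write $f=\sum_\beta f_\beta(x)y^\beta$. Reduce this factorization modulo $(y)^r$, and restrict scalars to the power series ring in $x$. The object $\wh c_1$ becomes $\wh c\otimes_kR/\fm^r$. The object $\wh c_2$ becomes the constant family $N_r\otimes\wh R$, where $N_r\in C$ underlies the restriction of $c$ to $\Spec R/\fm^r$. Hence multiplication by $f$ on $\wh c\otimes_kR/\fm^r$ factors through an algebraic object. Its matrix entries include $f_\beta\cdot\mathrm{id}_{\wh c}$ for $|\beta|<r$. So all the $f_\beta$ lie in $\mathfrak a(c)$. Ideals of $\wh R$ are closed, and therefore $f(x,x)\in\mathfrak a(c)$. Since $f(x,x)\notin\mathfrak p$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{alg}]
We induct on $|I|$, the case $|I|=1$ being trivial. The compact objects $c$ with $\wh c$ algebraic form a thick subcategory. By induction it contains $c\otimes\cO_{V_S}$ for every compact $c$ and every proper diagonal $V_S$. The sheaves $\cO_{V_S}$ generate the perfect complexes supported on $\Delta$. So, by (B), it contains all compact objects supported on $\Delta$.

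Since $Y_I$ is quasi-affine, $\cC_I^q|_{Y_I}$ is generated by the objects $M\otimes\cO$ with $M\in C^{\otimes I}$. By (B), it remains to treat a compact lift $c$ of $(M\oplus M[1])\otimes\cO$. By Lemma \ref{ideal}, $\mathfrak a(c)$ contains functions $f_1,\dots,f_s\in R$ whose common zero locus is $\Delta$. Pass to the Verdier quotient of $\wh C(\wh R)$ by the algebraic objects. There each $f_i$ acts on $\wh c$ by zero, so $\wh c$ is a retract of its tensor product with the Koszul complex of $f_1,\dots,f_s$. That tensor product comes from a compact object supported on $\Delta$, and so it vanishes in the quotient. Hence $\wh c$ is algebraic.
\end{proof}

\subsection{The Fusion Functor}
The functor $N\mapsto\wh N$ from $C$ to $\wh\cO$-modules in $\cC_I$ extends uniquely to a continuous $\wh D(V_I)$-linear functor on $\bC\otimes\wh D(V_I)$. Forgetting the module structure, we get a $D(V_I)$-linear functor
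\[ \rho:\bC\otimes\wh D(V_I)\to\cC_I,\qquad\rho(N\otimes\wh\cO)=\wh N\quad(N\in C). \]
Its restriction to the origin is the identity of $\bC$.

\begin{propn}\label{That}
The functor $\rho$ has a $D(V_I)$-linear left adjoint $\wh T$. In particular, $\wh T$ is adjointable and is an equivalence over the origin.
\end{propn}
\begin{proof}
By (A), it suffices to construct a left adjoint of $\rho^q$ on compact objects $c$. Restriction to the schemes $\Spec R/\fm^r$ gives a natural map
\[ \Hom(c,\rho^qb)\to\Hom_{\wh C(\wh R)}(\wh c,b),\qquad b\in C\otimes\Perf(\wh R). \]
It is an isomorphism, because $\rho^qb$ lies in the thick subcategory generated by the objects $\wh N$ and so is complete. By Proposition \ref{alg}, $\wh c$ is a compact object of $\bC\otimes\QCoh(\Spec\wh R)$. The functors $\Hom(c,\rho^q(-))$ and $\Hom(\wh c,-)$ are continuous and agree on compact objects. Hence they agree.
\end{proof}

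\begin{cor}\label{coh}
Let $Y\subset V_I$ be a locally closed union of strata, $a\in(\cC_I|_Y)^q$ a compact object, and $N\in C$. Then $\Hom(a,\wh N|_Y)$ is a coherent complex on $\wh Y$.
\end{cor}
\begin{proof}
It equals $\Hom(\wh Ta,N\otimes\wh\cO)$. The object $\wh Ta$ is compact in $\bC\otimes\QCoh(\wh Y)$, and $C$ is Ext-finite.
\end{proof}

Taking $Y=Y_I$ and $a=M\otimes\cO$ proves Theorem \ref{hol}.

\section{Equivalence of Categories}\label{equiv}
\subsection{Formal Connections}
\begin{lemma}\label{deligne}
A regular connection $H$ on $\wh Y_I$ has the form $\wh\cO\otimes L$, where $L$ is an algebraic connection on $Y_I$ with regular singularities. Consequently, a coherent object of $\wh D(Y_I)$ with regular cohomology lies in $\wh\iota(\Cons(Y_I))$.
\end{lemma}
\begin{proof}
If $d\geq2$, the complement of $\wh Y_I$ in $\Spec\wh R$ has codimension at least $2$. The sections of $H$ then form a finite $\wh R$-module with a flat connection, and such a connection is trivial.

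Let $d=1$, so that $\wh Y_I=\Spec\wh R[1/\delta]$ with $\delta=\prod_{i<j}(z_i-z_j)$. For each hyperplane choose a lattice as in the definition of regularity. Let $H_0\subset H$ consist of the sections lying in all these lattices. Since $H$ is projective, $H_0$ is a finite $\wh R$-module with $H_0[1/\delta]=H$. It is stable under the Euler vector field $\vartheta$, which is tangent to every hyperplane.

The eigenvalues of $\vartheta$ on $\fm^rH_0/\fm^{r+1}H_0$ are among those on $H_0/\fm H_0$, shifted by $r$. So $H_0$ is the product of the generalized eigenspaces of $\vartheta$, and these are finite dimensional. Their direct sum $L_0$ is a finite graded $R$-module with completion $H_0$. The module $L=L_0[1/\delta]$ consists of the $\vartheta$-finite vectors of $H$. It is therefore stable under the constant vector fields. So $L$ is an algebraic connection with $\wh\cO\otimes L=H$.

Intersecting the chosen lattices with the generic fiber of $L$ shows that $L$ is regular along each hyperplane. Compactify $V_I$ to a projective space. In standard coordinates near the hyperplane at infinity $t=0$, we have $\vartheta=-t\partial_t$. A finite dimensional $\vartheta$-stable space of generators of $L$ spans a $\vartheta$-stable lattice there. Deligne's criterion \cite[II.4.1]{De} (see also \cite{An}) says that a connection is regular if it is regular at the generic points of the boundary divisors of one normal compactification. Hence $L$ is regular.

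The last claim follows because $\wh\iota(\Cons(Y_I))$ is closed under extensions and colimits, by Lemma \ref{emb}, and a coherent complex is the colimit of its truncations.
\end{proof}

\subsection{Extension Across the Diagonal}
From now on $\cC$ is regular and of finite type. Let $\cC^c(\alpha)\subset\cC(\alpha)$ be the full subcategory of objects whose restriction to each stratum $Y_S$ lies in $\bC^{\otimes S}\otimes\Cons(Y_S)$, under (\ref{triv}). It is a module over $\Cons(U(\alpha))$. The pullback and external product functors of $\cC$ preserve these subcategories.

Let $U\subset U(\alpha)$ be an open union of strata. We say that $\cC$ is \emph{constructible over $U$} if $\cC^c(\alpha)|_U\simeq\Gamma(F)$ for a good $F$, and the induced functor $\Phi(F)\to\cC(\alpha)|_U$ is an equivalence. By Lemma \ref{emb}, it is enough to find an equivalence $\Phi(F)\simeq\cC(\alpha)|_U$ matching $\Gamma(F)$ with $\cC^c(\alpha)$ on each stratum. Constructibility is stable under pullbacks in $\cJ$ and external products, by Lemma \ref{bc}. It is local, by Corollary \ref{local} and Mayer--Vietoris.

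\begin{propn}\label{ext}
Suppose that $\cC$ is constructible over $V_S-0$ for all $S$ with $|S|\leq|I|$. Then it is constructible over $V_I$.
\end{propn}

We need two lemmas, both under the hypothesis of the proposition.

\begin{lemma}\label{reg}
The chiral operations of arity at most $|I|$ have regular cohomology.
\end{lemma}
\begin{proof}
It suffices to treat $H(M;N)$ for $M\in C^{\otimes I}$, and we may assume that $d=1$ and $|I|\geq3$. Let $W$ be a stratum of codimension one, with equation $z=z_i-z_j$. Its star $U'=W\cup Y_I$ is affine and is contained in $V_I-0$. Let $\Lambda=\cO(\wh{U'})$, and let $\Lambda'$ be its $z$-adic completion.

By constructibility, there is an adjointable functor $T_W:\cC_I|_{U'}\to\bC_W\otimes D(U')$ which is an equivalence over $W$. Over $Y_I$, the object $T_WM$ is compact in $\bC_W\otimes\Cons(Y_I)$. So it lies in the thick subcategory generated by the objects $M'\otimes L$, where $M'\in C_W$ and $L$ is a regular algebraic connection.

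Let $a$ and $b$ be the completions along $W$ of $\wh N|_{U'}$ and $T_W(\wh N|_{U'})$. They are modules over $\Lambda'$, and $a=T_W^Rb$. Choose a compact lift $c\in(\cC_I|_{U'})^q$ of $(M\oplus M[1])\otimes\cO$. By Corollary \ref{coh}, $\Hom(c,\wh N|_{U'})$ is coherent over $\Lambda$. So its completion $\Hom(c,a)$ is obtained by tensoring with $\Lambda'$. Inverting $z$, we see that the natural horizontal map
\begin{equation}\label{along}
H(M;N)\otimes_\Lambda\Lambda'\longrightarrow\Hom(M,a|_{Y_I})=\Hom(T_WM,b|_{Y_I})
\end{equation}
is an isomorphism.

For $M'\in C_W$, the complex $\Hom(M',b)$ is $z$-complete, and its reduction modulo $z$ is coherent by Corollary \ref{coh} applied to $W$. By (C) it is coherent over $\Lambda'$. Its connection has no pole along $W$. Hence the cohomology of
\[ \Hom(M'\otimes L,b|_{Y_I})=L^\vee\otimes\Hom(M',b)[1/z] \]
is regular along $W$, and so is the cohomology of (\ref{along}). The discrete valuation rings $\Lambda_{(z)}$ and $\Lambda'_{(z)}$ have the same completion, so their lattices correspond. Thus $H(M;N)$ has regular cohomology along $W$.
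\end{proof}

\begin{lemma}\label{pres}
Let $Y=Y_S$ be a stratum of $V_I-0$, and $M\in C^{\otimes S}$. Then the object $a=\wh T(M\otimes\cO)\in\bC\otimes\wh D(Y)$ lies in $\bC\otimes\wh\iota(\Cons(Y))$.
\end{lemma}
\begin{proof}
Fix $N\in C$. The object $a$ is compact in $\bC\otimes\QCoh(\wh Y)$, so its matrix coefficient $G=\Hom(N,a)$ is coherent. By Lemma \ref{deligne}, it suffices to show that $G$ has regular cohomology.

Let $N^\dagger\in\bC$ represent the functor $N'\mapsto\Hom(N,N')^*$ on $C$, and put $G'=\Hom(a,N^\dagger\otimes\wh\cO)$. Composition, followed by the canonical functional on $\Hom(N,N^\dagger)$, gives a pairing $G\otimes G'\to\wh\cO$ in $\wh D(Y)$. On affine open subsets of $\wh Y$, it identifies $G'$ with the dual of $G$. Indeed, this is a statement about quasi-coherent sheaves which holds when $a$ is replaced by $N'\otimes\cO$, and hence holds for every compact object. The cohomology sheaves of $G$ are vector bundles, so $H^{-i}(G')$ is the dual connection of $H^i(G)$.

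Write $N^\dagger$ as a filtered colimit of objects $N'\in C$. Since $\wh T$ is adjointable, $G'$ is the colimit of the complexes $\Hom(a,N'\otimes\wh\cO)=H(M;N')$. The coherent sheaf $H^{-i}(G')$ is therefore a quotient of some $H^{-i}(H(M;N'))$. It is regular by Lemma \ref{reg}, and so is its dual.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ext}]
Let $U=V_I-0$, and write $\cC_I|_U=\Phi(F^\circ)$. By Lemmas \ref{pres} and \ref{emb}, $\wh T$ carries $\Gamma(F^\circ)$ into the full subcategory $\bC\otimes\Cons(U)$ of $\bC\otimes\wh D(U)$. We get a $\Cons(U)$-linear functor
\[ T:\Gamma(F^\circ)\to\bC\otimes\Cons(U), \]
from which $\wh T|_U$ is recovered by extension of scalars. The right adjoint of $T$ is $\iota^R\circ\rho\circ\wh\iota$, which is continuous and linear. By Proposition \ref{ff}, $T$ comes from a natural transformation from $F^\circ$ to the constant functor $C$.

The category $E(V_I)$ is obtained from $E(U)$ by adjoining a terminal object. So this transformation extends $F^\circ$ to a good functor $F$ on $E(V_I)$, with $F(0)=C$. Now consider the two functors
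\[ \wh T:\cC_I\to\bC\otimes\wh D(V_I),\qquad\Phi(F)\to\bC\otimes D(V_I)\to\bC\otimes\wh D(V_I), \]
where the second is obtained from (\ref{TZ}) for the origin. Both are adjointable, both are equivalences over the origin, and they agree over $U$. By Lemma \ref{glue},
\[ \cC_I\simeq\Phi(F^\circ)\times_{\bC\otimes\wh D(U)}\big(\bC\otimes\wh D(V_I)\big)\simeq\Phi(F). \]
This equivalence extends the given identifications over $U$ and over the origin. Hence $\cC$ is constructible over $V_I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{phi}, it remains to show that $\cC$ is in the essential image of $\Phi$. We first prove by induction on $|I|$ that $\cC$ is constructible over $V_I$. For $|I|=1$ there is nothing to prove. In general, $V_I-0$ is covered by the open sets $U(I\surj J\surj*)$ with $|J|=2$. Over each of them $\cC_I$ is pulled back from $\boxtimes_j\cC_{I_j}$, and so it is constructible. Hence $\cC$ is constructible over $V_I-0$, and Proposition \ref{ext} applies. Taking products and open subsets, we see that $\cC$ is constructible over every $U(\alpha)$.

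The structure functors of $\cC$ restrict to comparison functors
\[ \Cons(U(\alpha))\otimes_{\Cons(U(\alpha'))}\cC^c(\alpha')\to\cC^c(\alpha) \]
for $\alpha\to\alpha'$, and similarly for external products. These become equivalences after extension of scalars to $D(U(\alpha))$. By Lemma \ref{emb}, a linear functor is a retract of its extension of scalars. So the comparison functors are equivalences.

Thus $\cC^c$ is an object of $\Fact(\alpha\mapsto\Cons(U(\alpha))\mbox{-modules})$, and $\cC$ is its extension of scalars. Each component of $\cC^c$ has the form $\Gamma(F_\alpha)$ with $F_\alpha$ good. By Proposition \ref{ff}, the $F_\alpha$ form an object of $\Fact(\alpha\mapsto\Fun(E(\alpha),\Cat))$. By Proposition \ref{discs}, this is a non-unital $E_{2d}$-algebra structure on $C$, and $\cC\simeq\Phi(C)$.
\end{proof}

\section{Complements}\label{compl}
\subsection{The Regularity Condition}
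Let $d=1$. A scalar $\lambda\in k^\times$ acts on all the $U(\alpha)$, and hence on chiral categories.

\begin{propn}
Let $\cC$ be of finite type. Suppose that for some $\lambda$ which is not a root of unity there is an equivalence $\lambda^*\cC\simeq\cC$ fixing the isomorphism classes of a set of generators of $C$. Then $\cC$ is regular, and so it comes from an $E_2$-monoidal category.
\end{propn}
\begin{proof}
It suffices to test regularity on generators $M_1,M_2,N$. For these, each cohomology $H$ of $H(M_1\boxtimes M_2;N)$ satisfies $\lambda^*H\simeq H$. By Theorem \ref{hol} and the Turrittin--Levelt theorem, $H$ has a finite set of exponential factors in $z^{-1/m}k[z^{-1/m}]$ for some $m$. This set is stable under $z^{1/m}\mapsto\lambda^{1/m}z^{1/m}$. A nonzero factor would have an infinite orbit, so all the factors vanish.
\end{proof}

\begin{rem}
Irregular chiral categories of finite type exist. Start with $D$-modules on the Beilinson--Drinfeld Grassmannian of $\mathbb G_m$. This is a chiral category of finite type, whose fiber is generated by objects $\delta_n$ for $n\in\mathbb Z$. For disjoint divisors $D=\sum m_xx$ and $D'=\sum n_yy$, put
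\[ w(D,D')=\sum_{x,y}\frac{m_xn_y}{(x-y)^2}. \]
This function is symmetric, biadditive and translation invariant. So tensoring the factorization equivalences with the exponential connections $e^w$ defines a new chiral category, with the same categories $\cC_I$. Its operation $H(\delta_1\boxtimes\delta_1;\delta_2)$ is the irregular connection $e^{\pm1/z^2}$.
\end{rem}

\subsection{Abelian Categories}
Units can be read off from the non-unital structure. By \cite[5.4.4.5]{HA}, $E_{2d}$-algebras are the non-unital ones with a quasi-unit, and their morphisms are those preserving it. In the semisimple case we recover the statement announced by Gaitsgory and Lurie, with the holonomicity conditions made explicit.

\begin{cor}
Let $B$ be a semisimple $k$-linear abelian category with finite dimensional Hom spaces. Consider the regular chiral categories of finite type with $C=D^b(B)$, such that $H(M_1\boxtimes M_2;N)$ is concentrated in degree $0$ for all $M_1,M_2,N\in B$. For $d=1$ these are equivalent to non-unital braided monoidal structures on $B$. For $d\geq2$ they are equivalent to non-unital symmetric monoidal structures on $B$.
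\end{cor}
\begin{proof}
By Theorem \ref{main}, the condition on $H$ says that $M_1\otimes M_2\in B$. The category $D^b(B)$ is the stable envelope of the additive category $B$. So $E_{2d}$-structures on $D^b(B)$ preserving $B$ are the same as $k$-linear $E_{2d}$-structures on the ordinary category $B$. These are braided for $d=1$ and symmetric for $d\geq2$.
\end{proof}

\begin{rem}
Theorem \ref{main} also covers non-semisimple examples, such as the bounded derived category of a braided finite tensor category. In the other direction, to apply it to a given category of modules over a chiral algebra one has to check finite type, translation equivariance and regularity. We have not carried out these checks for particular chiral algebras.
\end{rem}

\begin{thebibliography}{AMR}
\bibitem[An]{An} Y. Andr\'e, \emph{An algebraic proof of Deligne's regularity criterion}, RIMS K\^oky\^uroku Bessatsu B2 (2007).
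\bibitem[AMR]{AMR} D. Ayala, A. Mazel-Gee and N. Rozenblyum, \emph{Stratified noncommutative geometry}, Mem. Amer. Math. Soc. (2024).
\bibitem[BK]{BK} B. Bakalov and A. Kirillov, \emph{Lectures on tensor categories and modular functors}, AMS, 2001.
\bibitem[BD]{CHA} A. Beilinson and V. Drinfeld, \emph{Chiral algebras}, AMS, 2004.
\bibitem[CF]{CF} L. Chen and Y. Fu, \emph{An extension of the Kazhdan--Lusztig equivalence}, arXiv:2111.14606.
\bibitem[De]{De} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, 1970, with erratum.
\bibitem[Ga1]{Ga} D. Gaitsgory, \emph{Twisted Whittaker model and factorizable sheaves}, arXiv:0705.4571.
\bibitem[Ga2]{Ga2} D. Gaitsgory, \emph{Sheaves of categories and the notion of 1-affineness}, Contemp. Math. 643 (2015).
\bibitem[HPT]{HPT} P. Haine, M. Porta and J.-B. Teyssier, \emph{Exodromy beyond conicality}, arXiv:2401.12825.
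\bibitem[HTT]{HTT} R. Hotta, K. Takeuchi and T. Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Birkh\"auser, 2008.
\bibitem[Hu]{Hu} Y.-Z. Huang, \emph{Differential equations and intertwining operators}, Commun. Contemp. Math. 7 (2005).
\bibitem[JSZ]{JSZ} B. T. Jensen, X. Su and A. Zimmermann, \emph{Degeneration-like orders in triangulated categories}, J. Algebra Appl. 4 (2005).
\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, \emph{Tensor structures arising from affine Lie algebras I--IV}, J. Amer. Math. Soc. 6--7 (1993--94).
\bibitem[Lu]{HA} J. Lurie, \emph{Higher Algebra}, 2017.
\bibitem[Ne]{Ne} A. Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ec. Norm. Sup. 25 (1992).
\bibitem[Ra]{Ras} S. Raskin, \emph{Chiral categories}, preprint.
\bibitem[Ro]{Ro} N. Rozenblyum, \emph{Modules over a chiral algebra}, arXiv:1010.1998.
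\bibitem[TCC]{TCC} \emph{Topological chiral categories}, notes of talk T-5, Winter School on Local Geometric Langlands, 2018.
\end{thebibliography}

\end{document}
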